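# Isoparametric hypersurfaces in symmetric spaces of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an isoparametric hypersurface in a symmetric space of nonpositive curvature is homogeneous, or is one of the tubes of Domínguez-Vázquez and Sanmartín-López, or is the canonical extension of an isoparametric hypersurface of a rank one space. We assume neither completeness nor any condition on the principal curvatures. This completes the classification in every such space whose rank one boundary components are real or complex hyperbolic. It contains the recent classification in $\mathbb H^m\times\mathbb H^n$ by Li, Tan and Yao.

## 1. Introduction

A hypersurface is *isoparametric* if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. It is *homogeneous* if it is an orbit of a closed connected group of isometries. Our hypersurfaces are connected and embedded, but need not be complete. Symmetric spaces are simply connected, and each irreducible factor may be scaled arbitrarily.

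### Previous results

Isoparametric hypersurfaces were classified in $\mathbb R^n$ by Segre [Se], in real hyperbolic space $\mathbb H^n$ by Cartan [Ca], and in complex hyperbolic space by Díaz-Ramos, Domínguez-Vázquez and Sanmartín-López [DDS].

In nonflat noncompact spaces of higher rank, the unconditional classifications known to us concern products of two space forms:

- $\mathbb H^2\times\mathbb H^2$, by Gao, Ma and Yao [GMY];
- factors with different curvature signs, by de Lima and Pipoli [LP1, LP2], Tan, Xie and Yan [TXY], and Chen, Liu and Yang [CLY];
- $\mathbb H^m\times\mathbb H^n$ with equal curvatures, by Li, Tan and Yao [LTY], using the constant angle theorem of [LP2]. All isoparametric hypersurfaces there are open parts of homogeneous ones.

Homogeneous hypersurfaces in symmetric spaces of noncompact type are classified, by work of Berndt and Tamaru [BT], Díaz-Ramos, Domínguez-Vázquez and Otero [DDO], and Sanmartín-López and Solonenko [SS]. For spaces of mixed type see [OST]. Two constructions of inhomogeneous isoparametric hypersurfaces in higher rank are known, due to Domínguez-Vázquez [DV] and to Domínguez-Vázquez and Sanmartín-López [DS]. We prove that there are no others.

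### New results

Let $X=G/K$ be a symmetric space of nonpositive curvature, with transvection group $G$ and base point $o$. Let $G=NAK$ be an Iwasawa decomposition, with the translations of the Euclidean factor included in $A$. Define
$$I:X\to\mathfrak a,\qquad I(n\exp(H)o)=H.$$
Let $\rho\in\mathfrak a\cong\mathfrak a^*$ be half the sum of the positive roots, counted with multiplicity.

For a simple root $\alpha$, let $X_\alpha\subset X$ be the corresponding *boundary component*. It is the totally geodesic rank one symmetric subspace whose roots are the roots in $\mathbb R\alpha$. Put
$$\mathfrak h_\alpha=\ker\alpha\oplus\bigoplus_{\beta>0,\ \beta\notin\mathbb R\alpha}\mathfrak g_\beta .$$
The orbits of $\exp\mathfrak h_\alpha$ are minimal, and they are the fibres of a Riemannian submersion $\pi_\alpha:X\to X_\alpha$ (see [Ta, DV]).

**Theorem A.** *A hypersurface $M$ in a symmetric space $X$ of nonpositive curvature is isoparametric if and only if one of the following holds, for some Iwasawa decomposition.*

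1. *$M$ is an open part of a homogeneous hypersurface.*
2. *$M$ is an open part of $I^{-1}(T)$, where $T\subset\mathfrak a$ is a tube around an affine subspace that has codimension at least two and is parallel to $\rho$.*
3. *For some simple root $\alpha$, $M$ is locally $\pi_\alpha^{-1}(M')$, where $M'$ is an isoparametric hypersurface of $X_\alpha$.*

Case 2 is the construction of [DS], and case 3 is that of [DV]. A compact factor produces no new mixed examples:

**Theorem B.** *Let $X_c$ and $X'$ be symmetric spaces, with $X_c$ of compact type and $X'$ of nonpositive curvature. Every isoparametric hypersurface of $X_c\times X'$ is locally $M'\times X'$ or $X_c\times M'$, with $M'$ isoparametric in the corresponding factor.*

**Corollary C.** *If $X$ has nonpositive curvature and a reduced root system, every isoparametric hypersurface falls under case 1 or 2. If moreover $X$ is of noncompact type and rank two, every isoparametric hypersurface is an open part of a homogeneous one.*

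The second statement covers $\mathbb H^m\times\mathbb H^n$ with arbitrary curvatures. It also covers irreducible spaces such as $SL_3(\mathbb R)/SO_3$, $SL_3(\mathbb C)/SU_3$, $SO^0_{2,n}/SO_2SO_n$ and $G_2^2/SO_4$.

**Corollary D.** *Let $X=\mathbb R^l\times\mathbb H^{n_1}\times\dots\times\mathbb H^{n_k}$, where $n_i\ge2$ and $\mathbb H^{n_i}$ has curvature $-\kappa_i^2$, $\kappa_i>0$. The isoparametric hypersurfaces of $X$ are exactly the open parts of the following:*

- *(a) the product of a complete isoparametric hypersurface of one $\mathbb H^{n_i}$ with the other factors;*
- *(b) $\{(y,x):(y,b_1(x_1),\dots,b_k(x_k))\in T\}$, where the $b_i$ are Busemann functions and $T\subset\mathbb R^{l+k}$ is a hyperplane;*
- *(c) the same, with $T$ a tube around an affine subspace of codimension at least two parallel to $(0,(n_1-1)\kappa_1,\dots,(n_k-1)\kappa_k)$;*
- *(d) $\{(y,x):d(\Psi x_i,x_j)=r\}$, where $i\ne j$, $n_i=n_j$, $r>0$, and $\Psi:\mathbb H^{n_i}\to\mathbb H^{n_j}$ is a homothety.*

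The main theorem of [LTY] is the case $l=0$, $k=2$, $\kappa_1=\kappa_2$, in which (c) is empty.

All the $X_\alpha$ are real or complex hyperbolic unless $X$ has a factor $Sp_{p,q}/Sp_pSp_q$ with $p\ne q$, or a Cayley hyperbolic plane. Apart from these exceptions, Theorem A and the results cited above give a complete classification in nonpositive curvature. For the exceptions, Theorem A reduces the problem to quaternionic hyperbolic spaces and the Cayley hyperbolic plane. We do not settle those two rank one cases.

**Method.** We first control the Weyl chamber type of the normal vector. This uses a separation identity for a two-parameter Jacobian, an idea taken from [LTY]. When the type is constant, the hypersurface corresponds to a Lagrangian submanifold of an adjoint orbit, and its parallel hypersurfaces have a homogeneous limit at infinity. Pointwise bounds on all derivatives then let us transfer symmetries from the limit back to $M$.

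We use the standard structure theory of symmetric spaces freely [He, Kn].

## 2. Preliminaries

In Sections 2 and 3, $X=G/K$ is any symmetric space, $G$ is its transvection group, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ with $\mathfrak p=T_oX$.

Let $f$ be a function with $|\nabla f|=1$ on a connected open set $U$. Put $\nu=\nabla f$, $S=\nabla\nu$ and $R_\nu=R(\cdot,\nu)\nu$. In a parallel frame, the differential at $p$ of $q\mapsto\exp_q(t\nu_q)$ solves
$$\mathcal J''+R_\nu\mathcal J=0,\qquad \mathcal J(0)=1,\quad \mathcal J'(0)=S_p .$$
This equation has constant coefficients, so $J_p=\det\mathcal J$ is an exponential polynomial. Where $J_p\neq0$, the operator $S(t)=\mathcal J'\mathcal J^{-1}$ is symmetric and satisfies
$$S'+S^2+R_\nu=0,\qquad \operatorname{tr}S=J_p'/J_p .$$
For small $t$ it is the Hessian of $f$ along the geodesic. When $R_\nu\le0$ we write $D=\sqrt{-R_\nu}$.

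Call $f$ a *solution* if $|\nabla f|=1$ and $\Delta f=h(f)$, where $h=j'/j$ and
$$j(t)=\sum_\lambda P_\lambda(t)e^{\lambda t}$$
is a real exponential polynomial without zeros on $f(U)$. The $P_\lambda$ are nonzero polynomials, and the numbers $\lambda\in\mathbb C$ are the *exponents*. The signed distance to a small piece of an isoparametric hypersurface $M$ is a solution, with $j=J_p$ for $p\in M$. Every solution satisfies
$$J_p(t)=\frac{j(f(p)+t)}{j(f(p))}\qquad(p\in U,\ t\in\mathbb R).\tag{1}$$
If $\phi'=1/j$, then $\phi(f)$ is harmonic. Hence solutions and isoparametric hypersurfaces are real analytic.

A space of Jacobi fields is *Lagrangian* if it has half the full dimension and the Wronskian vanishes on it. The focal points of such a space are isolated. In particular:

**(F)** The determinant of a Lagrangian space of Jacobi fields is not identically zero.

**Lemma 1.** *For a solution $f$ and $k\ge1$, the number $|\nabla^kf(p)|$ is bounded in terms of $X$, $k$, and an upper bound for $|h^{(i)}(f(p))|$, $0\le i\le 2k$.*

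*Proof.* Let $\phi''+h\phi'=0$, with $\phi=0$ and $\phi'=1$ at $f(p)$. Then $u=\phi(f)$ is harmonic. Since $\nabla R=0$, commuting derivatives gives $\Delta\nabla^lu=\mathcal R_l\nabla^lu$ with parallel endomorphisms $\mathcal R_l$. So for any parallel quadratic form $q$,
$$\Delta\, q(\nabla^lu)=2\sum_i q(\nabla_{e_i}\nabla^lu)+2q(\mathcal R_l\nabla^lu,\nabla^lu).$$
By induction,
$$\Delta^k(u^2)=2^k|\nabla^ku|^2+\sum_{l<k}q_{k,l}(\nabla^lu),$$
where the $q_{k,l}$ are parallel quadratic forms depending only on $X$. The left side is $\big((\partial^2+h\partial)^k\phi^2\big)(f)$. This bounds $|\nabla^ku(p)|$ inductively. Finally, $f=\phi^{-1}(u)$. ∎

**Lemma 2.** *Let $D\ge0$ be a constant symmetric operator. Let $S(t)$ be a symmetric solution of $S'+S^2=D^2$ on all of $\mathbb R$, with constant trace. Then $S^2=D^2$ and $SD=DS$.*

*Proof.* We first recall the classical bound $-D\le S\le D$. For a unit vector $w$, put $z=e^{-tD}w$ and $\psi=\langle(S+D)z,z\rangle$. For $t\geq 0$,
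$$\psi'=-|(S+D)z|^2\le-\psi^2 .$$
As $\psi$ does not blow up, $\psi(0)\ge0$. Translating in time gives $D+S\ge0$ everywhere. Applying this to $-S(-t)$ gives $D-S\ge0$.

Now $\operatorname{tr}\big((D-S)(D+S)\big)=\operatorname{tr}S'=0$, so $(D-S)(D+S)=0$. Take symmetric and skew parts. ∎

## 3. The type of the normal vector

Write $X=X_c\times X_e\times X_n$, with factors of compact, Euclidean and noncompact type. Fix a maximal abelian subspace $\mathfrak a=\mathfrak a_c\oplus\mathfrak a_e\oplus\mathfrak a_n$ of $\mathfrak p$ and a closed Weyl chamber in it. Every tangent vector is $G$-conjugate to a unique vector of this chamber, called its *type*. We say that $f$ has *constant type* if $\nabla f$ does.

**Proposition 3.** *Let $f$ be a solution. On some nonempty connected open subset of $U$, one of the following holds.*

- *(a) $\nu$ is tangent to $X_c$.*
- *(b) $\nu$ is tangent to $X_n$ and has constant type, and $j$ has at least two exponents, all real.*
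- *(c) $\nu$ is tangent to $X_e\times X_n$, and $j=P(t)e^{\lambda t}$. Moreover, there is a solution $f_0$, of constant type and with constant Laplacian, such that $\nu_p$ lies in every maximal abelian subspace of $T_pX$ containing $\nabla f_0(p)$.*

*Proof.* **Step 1: a moving frame.** Near a point where the number of roots vanishing on the type of $\nu$ is minimal, the type stays in one open face of the chamber. All vectors of that face have the same stabilizer in $K$ and the same centralizer in $\mathfrak g$. After shrinking $U$ we can therefore write
$$\nu_q=g(q)_*a(q),\qquad g(q)o=q,$$
with $g:U\to G$ smooth and $a$ a smooth map into the face.

Identify the weights of $\mathfrak a$ on $\mathfrak g_{\mathbb C}$, including zero, with vectors in $\mathfrak a_n\oplus i\mathfrak a_c$, using the bilinear extension of the metric. Let $\mathcal E$ be the finite set of sums of $\dim X$ weights. Shrink $U$ so that each function $\langle m-m',a\rangle$, for $m,m'\in\mathcal E$, vanishes identically or nowhere.

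Let $\mathfrak b=\mathfrak b_c\oplus\mathfrak b_e\oplus\mathfrak b_n$ be spanned by the three components of all the $a(q)$. If $\langle m-m',a\rangle\equiv0$, taking real and imaginary parts shows that $m-m'\perp\mathfrak b$. Replace $\mathcal E$ by its projection to $\mathfrak b_n\oplus i\mathfrak b_c$. Then, at every $p\in U$, the numbers $\langle m,a(p)\rangle$ for $m\in\mathcal E$ are distinct.

For $b\in\mathfrak b$, put $V_b=g_*b$. Let $\vartheta=g^{-1}dg$, and identify $T_qX$ with $\mathfrak p$ by $g(q)$. Then
$$Sv=da(v)+[\vartheta_{\mathfrak k}v,a],\qquad \nabla_vV_b=[\vartheta_{\mathfrak k}v,b].\tag{2}$$
The bracket terms are orthogonal to $\mathfrak a$, and anything commuting with $a$ commutes with $\mathfrak b$. Thus $\nabla\langle a,b\rangle=SV_b$, and $Sv=0$ implies $\nabla_vV_b=0$.

**Step 2: a separation identity.** For $\tau\in\mathbb R$ and $H\in\mathfrak b$, define at $p$
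$$Q_p(\tau,H)=\det\big(\operatorname{pr}_{\mathfrak p}\circ\, e^{-\operatorname{ad}H}\circ\vartheta+\tau\,da\big).$$
The map
$$q\mapsto\exp_q(\tau\nu+V_b)=g(q)\exp(\tau a(q)+b)\,o$$
has Jacobian $Q_p(\tau,\tau a(p)+b)$ at $p$. In particular, $Q_p(t,ta(p))=J_p(t)$.

The function $Q_p$ is a combination of the $e^{\langle m,H\rangle}$, $m\in\mathcal E$, with coefficients polynomial in $\tau$. Comparing with (1), and writing $f=f(p)$, we obtain
$$j(f)\,Q_p(\tau,H)=\sum_\lambda P_\lambda(f+\tau)\,e^{\lambda f+\langle m_\lambda,H\rangle}.\tag{3}$$
Here $m_\lambda$ is the unique element of $\mathcal E$ with $\langle m_\lambda,a(p)\rangle=\lambda$. Since $U$ is connected, $m_\lambda$ does not depend on $p$.

Suppose that $b\in\mathfrak b$ and that $\langle a,b\rangle\equiv c$ is constant. Then $SV_b=0$. So the integral curves of $V_b$ are geodesics, along which $\nu$ is parallel and $f$ increases at rate $c$. The map $\exp(t\nu+sV_b)$ is therefore the flow of $V_b$ for time $s$, followed by $\exp(t\nu)$. For small $s$, the chain rule and (1) give
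$$Q_p(t,ta+sb)=\frac{j(f+cs+t)}{j(f+cs)}\,Q_p(0,sb).$$
Insert (3), and compare the leading coefficients of the polynomials multiplying $e^{\lambda t}$:
$$e^{s(\langle m_\lambda,b\rangle-\lambda c)}=\frac{j(f)\,Q_p(0,sb)}{j(f+cs)}.$$
Hence
$$\langle m_\lambda,b\rangle-\lambda c\quad\text{is real and independent of }\lambda.\tag{4}$$

**Step 3: cases (a) and (b).** If some exponent $\lambda$ is not real, take $b=\operatorname{Im}m_\lambda\in\mathfrak b_c$ and $c=\operatorname{Im}\lambda$. Then (4) gives $|b|^2=c^2$. Since $\langle a,b\rangle=c\neq0$ and $|a|=1$, we get $a=b/c$. This is (a).

Assume now that all exponents are real. Then $J_p$ has no zeros on some half-line. If $a(p)$ had a nonzero compact component, $R_\nu$ would have a unit eigenvector $w$ with eigenvalue $\kappa>0$. The function $\sigma=\langle S(t)w,w\rangle$ would satisfy $\sigma'\le-\sigma^2-\kappa$ on that half-line, which is impossible. So $\mathfrak b_c=0$, and we may discard $X_c$.

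If there are two exponents $\lambda\ne\lambda'$, take $b=m_\lambda-m_{\lambda'}\in\mathfrak b_n$ and $c=\lambda-\lambda'$. Again (4) gives $|b|^2=c^2$, so $a=b/c$. This is (b).

**Step 4: case (c).** Let $j=P(t)e^{\lambda t}$, and let $\Pi$ be the orthogonal projection onto $\mathfrak b$. By (2), $da=\Pi S$. Setting $H=0$ in (3) gives
$$\det(1+\tau\Pi S)=P(f+\tau)/P(f).$$
Thus $\operatorname{tr}(\Pi S)=(P'/P)(f)$ and $\operatorname{tr}(\Pi S\Pi S)=-(P'/P)'(f)$.

Since $S\nu=0$, the projection $\Pi$ is parallel along $\nu$. Also $R_\nu\Pi=0$. The Riccati equation gives
$$\operatorname{tr}(\Pi S^2)=-\nu\operatorname{tr}(\Pi S)=\operatorname{tr}(\Pi S\Pi S).$$
So $(1-\Pi)S\Pi=0$, and $S$ preserves $\mathfrak b$ and $\mathfrak b^\perp$. By (1), the determinant of $\mathcal J(t)$ on $\mathfrak b^\perp$ is $e^{\lambda t}$. Lemma 2, applied on $\mathfrak b^\perp$, shows that $S$ commutes with $D$.

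Fix $p_0\in U$ and take $b=a(p_0)$. For a positive root $\beta$, the operator $D$ acts on $\mathfrak p\cap(\mathfrak g_\beta+\mathfrak g_{-\beta})$ by $\beta(a)$. By (2), $\nabla V_b=CS$, where $C$ vanishes on $\ker D$ and acts on the remaining root spaces by $\beta(b)/\beta(a)$.

By Step 1, $\beta(a(p))=\beta'(a(p))$ implies $\beta(b)=\beta'(b)$. So at each point $C$ is a function of $D$, and $CS$ is symmetric. Hence locally $V_b=\nabla f_0$. This unit field has constant type, and by (3),
$$\Delta f_0=\partial_s|_{s=0}\,Q_p(0,sb)=\langle m_\lambda,b\rangle$$
is constant. The last assertion of (c) holds because $a(p)$ and $b$ have the same centralizer. ∎

## 4. Solutions of constant type

In Sections 4 and 5, $X$ has nonpositive curvature and $f$ is a solution of constant type.

Let $B$ be the invariant symmetric form on $\mathfrak g$ that equals the metric on $\mathfrak p$, makes $\mathfrak k$ orthogonal to $\mathfrak p$, and is negative definite on $\mathfrak k$. Define $\mu:TX\to\mathfrak g$ by $\mu(g_*v)=\operatorname{Ad}(g)v$ for $v\in\mathfrak p$. Regarding $Y\in\mathfrak g$ as a Killing field, we have
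$$Yf=B(Y,\mu\circ\nu).\tag{5}$$

Take any $o\in U$ as base point, and put $a=\nu_o\in\mathfrak p$. Decompose $\mathfrak g=\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$ according to the sign of the eigenvalues of $\operatorname{ad}a$. The orbit $\mathcal O=\operatorname{Ad}(G)a$ carries the Kirillov–Kostant–Souriau symplectic form
$$\omega_\xi([Y,\xi],Z)=B(Y,Z).$$

On $\mathfrak p$ we have $D^2=(\operatorname{ad}a)^2$. Put $W=\operatorname{im}D=[\mathfrak k,a]$. Then
$$T_a\mathcal O=\mathfrak g^-\oplus\mathfrak g^+=\{[v,a]+w:\ v,w\in W\}.$$
Identify $[v,a]+w$ with the $W$-valued Jacobi field having initial value $v$ and initial derivative $w$. Then $\omega$ is the Wronskian, and $e^{-t\operatorname{ad}a}$ is translation in time by $t$.

Since the type is constant, $S$ takes values in $W$, and so vanishes on $W^\perp$. The differential of $\mu\circ\nu$ at $o$ is $v\mapsto[v,a]+Sv$. The same holds at every point. So $\mu\circ\nu$ has constant rank $\dim W$, and maps a neighbourhood of $o$ onto an analytic Lagrangian submanifold $\Lambda\subset\mathcal O$, with
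$$L:=T_a\Lambda=\{[v,a]+Sv:\ v\in W\}.$$
We call $\Lambda$ the *Lagrangian of $f$*, and we may take it contractible. It allows us to continue $f$ beyond $U$.

**Lemma 4.** *Let $\Lambda\subset\mathcal O$ be any contractible analytic Lagrangian submanifold containing $\mu(\nu_q)$ for all $q$ near $o$. Put*
$$\tilde\Lambda=\{v\in G_*a\subset TX:\ \mu(v)\in\Lambda\}.$$
*The Liouville form has a primitive $\tilde f$ on $\tilde\Lambda$ with $\tilde f\circ\nu=f$ near $o$. Near every $v\in\tilde\Lambda$ with $j(\tilde f(v))\ne0$, the set $\tilde\Lambda$ is the graph of the gradient of a solution. This solution has the same $j$, and its values are given by $\tilde f$.*

*Proof.* The map $\mu:G_*a\to\mathcal O$ is a fibre bundle with fibre $Z_G(a)/Z_K(a)\cong\ker D$. So $\tilde\Lambda$ is connected and simply connected, and has dimension $\dim X$.

The Liouville form of $G_*a$ pulls back to $B(a,g^{-1}dg)$ on $G$, so its differential is $-\mu^*\omega$. Hence $\tilde\Lambda$ is Lagrangian in $TX$, and $\tilde f$ exists.

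The geodesic flow $\Phi_t$ preserves $\mu$, and therefore $\tilde\Lambda$. Let $\Omega$ be the pullback to $\tilde\Lambda$ of the volume form of $X$. By (1),
$$j(\tilde f)\,\Phi_t^*\Omega=j(\tilde f+t)\,\Omega$$
on an open set. By analyticity, this holds on all of $\tilde\Lambda$.

Suppose $j(\tilde f(v))\ne0$. If $\Omega_v=0$, then $(\Phi_t^*\Omega)_v=0$ for all $t$, contradicting (F). So the projection $\tilde\Lambda\to X$ is a local diffeomorphism at $v$, and $\tilde\Lambda$ is locally a gradient graph. Differentiating the identity at $t=0$ shows that the Laplacian is $(j'/j)(\tilde f)$. ∎

Let $H\in\mathfrak p$ commute with $a$, and suppose that $H\perp a$ or that $h$ is constant. The vectors $v_s=\exp(sH)_*a$, $s\in\mathbb R$, satisfy $\mu(v_s)=a$, so they lie in $\tilde\Lambda$. The value $\tilde f(v_s)=f(o)+s\langle H,a\rangle$ is never a zero of $j$.

Lemma 4 therefore gives a solution near $\exp(sH)o$. Pulling it back by $\exp(sH)$, we get a solution $f_s$ near $o$, for every real $s$, with
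$$f_s(o)=f(o)+s\langle H,a\rangle,\qquad \nabla f_s(o)=a,\qquad\text{Lagrangian } e^{-s\operatorname{ad}H}\Lambda.\tag{6}$$

**Lemma 5.** *If such an $H$ satisfies $[H,L]\subset L$, then $Hf\equiv\langle H,a\rangle$.*

*Proof.* The derivatives of $h$ at $f_s(o)$ do not depend on $s$. By Lemma 1, $\nabla^kf_s(o)$ is bounded in $s\in\mathbb R$ for each $k\ge1$.

The operator $\operatorname{ad}H$ is diagonalizable over $\mathbb R$. Choose an invariant complement $L'$ of $L$ in $\mathfrak g$. Near $a$, write $\Lambda=\{a+z+\psi(z)\}$ for an analytic germ $\psi:L\to L'$. Then $e^{-s\operatorname{ad}H}\Lambda$ is the graph of
$$\psi_s=e^{-s\operatorname{ad}H}\circ\psi\circ e^{s\operatorname{ad}H}.$$
It is also parametrized by $W\ni w\mapsto\mu\big(\nabla f_s(\exp_ow)\big)$. At $0$, this map has the injective differential $w\mapsto[w,a]+Sw$, independent of $s$, because the tangent space $L$ determines the Hessian. Its higher derivatives at $0$ are bounded in $s$. Hence each Taylor coefficient of $\psi_s$ is bounded in $s$.

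In eigenbases of $\operatorname{ad}H$, each such coefficient has the form $Ce^{cs}$ with $c$ real. Being bounded on $\mathbb R$, it is constant. So $\psi_s=\psi$ as germs, and the field $\xi\mapsto[H,\xi]$ is tangent to $\Lambda$ near $a$.

For $Z\in T_\xi\Lambda$ we now have $B(H,Z)=\omega([H,\xi],Z)=0$. By (5) and analyticity, $Hf$ is constant. ∎

**Proposition 6.** *If $\Delta f$ is constant, then $S^2=D^2$, and there is an Iwasawa decomposition $G=NAK$ with $a\in\mathfrak a$ and $f=f(o)+\langle a,I\rangle$.*

The vector $a$ need not lie in the positive chamber of this decomposition.

*Proof.* Here $j$ is an exponential, so Lemma 2 gives $S^2=D^2$. Hence
$$[a,[v,a]+Sv]=-\big([Sv,a]+S(Sv)\big),$$
and $[a,L]\subset L$. By Lemma 5, $af\equiv1$. The base point was arbitrary, so by (5),
$$B(\mu(\nu_p),\mu(\nu_q))=1\qquad(p,q\in U).$$

Thus the span $\mathfrak u$ of the differences $\mu(\nu_p)-\mu(\nu_q)$ is $B$-isotropic. Its orthogonal $\mathfrak q=\{Y:Yf\text{ is constant}\}$ is a subalgebra containing $\mathfrak u$. Since $[\mathfrak q,\mathfrak q^\perp]\subset\mathfrak q^\perp$, the space $\mathfrak u$ is a subalgebra too. It is solvable: a nonzero Levi factor would contain a nonzero element conjugate into $\mathfrak k$, on which $B$ is negative.

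The space $\mathfrak u$ is spanned by the spaces $L$ at the various points of $U$. Each of these splits as $(L\cap\mathfrak g^+)\oplus(L\cap\mathfrak g^-)$, so it is spanned by nilpotent elements of $[\mathfrak g,\mathfrak g]$. By Lie's theorem, all elements of $\mathfrak u$ are nilpotent.

By the conjugacy of maximal unipotent subgroups [BoT, §8], $\mathfrak u\subset\mathfrak n$ for some Iwasawa decomposition. We can keep the given $K$, since $K$ is transitive on the conjugates of $\mathfrak n$. Then $\mathfrak a+\mathfrak n\subset\mathfrak n^\perp\subset\mathfrak q$, and so $\mathfrak n=[\mathfrak a,\mathfrak n]$ annihilates $f$. Hence $a\in\mathfrak a$, and $f-\langle a,I\rangle$ is annihilated by the transitive algebra $\mathfrak a+\mathfrak n$. ∎

## 5. Symmetries from the limit at infinity

Assume in addition that all exponents of $j$ are real. Consider the subalgebra
$$\mathfrak s=\{Y\in\mathfrak g:\ Yf=0\}.$$
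By analyticity, it does not change when $U$ is shrunk.

Let $\mathcal P=Z_G(a)\exp\mathfrak g^+$ be the parabolic subgroup fixing the forward endpoint of the geodesic $\exp(ta)o$. Let $x:\mathcal O\to G/\mathcal P$ be the endpoint map $\operatorname{Ad}(g)a\mapsto g\mathcal P$. We choose the base point $o$ so that the following hold near $o$:

- the map $x\circ\mu\circ\nu$ has constant rank;
- the dimension of $\mathfrak s\cap\mu(T_qX)$ is constant.

Both conditions hold on an open dense subset of $U$.

Since $\operatorname{ad}a$ is diagonalizable over $\mathbb R$, the limits
$$L_\infty=\lim_{t\to+\infty}e^{-t\operatorname{ad}a}L,\qquad \bar{\mathfrak s}=\lim_{t\to+\infty}e^{-t\operatorname{ad}a}\mathfrak s$$
exist in the respective Grassmannians. The space $\bar{\mathfrak s}$ is a subalgebra.

**Lemma 7.** *There is a solution $f_\infty$ near $o$, of constant type and with constant Laplacian, such that $\nabla f_\infty(o)=a$, its Lagrangian has tangent space $L_\infty$ at $a$, and*
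$$\bar{\mathfrak s}\subset\mathfrak s_\infty:=\{Y:\ Yf_\infty=0\}.$$

*Proof.* **Extending $\Lambda$.** We use the usual conormal description of Lagrangians. The fibre of $x$ over $z=g\mathcal P$ is the affine space $\operatorname{Ad}(g)(a+\mathfrak g^+)$. The form $B$ identifies its direction space with $T_z^*(G/\mathcal P)$. For $Z$ in this direction space, $\omega(w,Z)=Z(dx(w))$.

Shrink $\Lambda$ so that $x$ maps it submersively, with connected fibres, onto an embedded analytic ball $\Sigma$. As $\Lambda$ is Lagrangian, the tangent space of its fibre over $z$ is everywhere the annihilator of $T_z\Sigma$. So each fibre is open in an affine subspace.

Replace each fibre by that whole affine subspace. The enlarged $\Lambda$ is an analytic affine bundle over $\Sigma$. It is contractible and closed in $x^{-1}(\Sigma)$. By analyticity, it is still Lagrangian and $B$-orthogonal to $\mathfrak s$. Apply Lemma 4 to it.

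**Continuing $f$ to balls of fixed size.** Let $\mathcal B=\{\exp(Z)\mathcal P:\ Z\in\mathfrak g^-,\ |Z|<r_0\}$, for a Euclidean norm making the eigenspaces of $\operatorname{ad}a$ orthogonal. Take $r_0$ so small that $\Sigma\cap\mathcal B$ is closed in the open set $\mathcal B$. For $t\ge0$ we have $\exp(ta)\mathcal B\subset\mathcal B$.

Give $G_*a$ the metric induced by the Sasaki metric. Choose a closed ball $\mathcal K$ of radius $r>0$ about $a$ with $x(\mu(\mathcal K))\subset\mathcal B$. Then $\mathcal K_t=\exp(ta)_*\mathcal K$ is the $r$-ball about $\Phi_t(a)$, and $x(\mu(\mathcal K_t))\subset\mathcal B$. Hence $\tilde\Lambda\cap\mathcal K_t$ is compact for all $t\ge0$.

Since the exponents are real, there is a $t_1$ such that $j$ has no zeros on $[t_1,\infty)$, and $h$ and each of its derivatives are bounded there. Moreover, $h(t)$ tends to the largest exponent as $t\to\infty$. By Lemmas 4 and 1, at points where $\tilde f\ge t_1$ the manifold $\tilde\Lambda$ is locally a gradient graph, with Hessian bounded by a fixed constant $C$.

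Let $\varepsilon=\min(1,r/(1+C))$, and suppose $f(o)+t\ge t_1+1$. Lift a unit speed geodesic of length less than $\varepsilon$ from $\exp(ta)o$ to $\tilde\Lambda$, starting at $\Phi_t(a)$. The lift has speed at most $1+C$, and $\tilde f$ changes along it at rate at most $1$. So it stays in the compact set $\tilde\Lambda\cap\mathcal K_t\cap\{\tilde f\ge t_1\}$, and exists for the full length. These lifts define a section of $\tilde\Lambda$, and hence a solution, on the $\varepsilon$-ball about $\exp(ta)o$.

**Passing to the limit.** Pull this solution back by $\exp(ta)$ and subtract $t$. We get functions $f^t$ on the $\varepsilon$-ball about $o$, with gradients in $G_*a$, such that
$$f^t(o)=f(o),\qquad\nabla f^t(o)=a,\qquad\Delta f^t=h(f^t+t).$$
The Lagrangian of $f^t$ has tangent space $e^{-t\operatorname{ad}a}L$ at $a$, and $e^{-t\operatorname{ad}a}\mathfrak s$ annihilates $f^t$. By Lemma 1 and Arzelà–Ascoli, a subsequence converges smoothly on compact sets. Its limit is the required $f_\infty$. ∎

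**Lemma 8.** $\mathfrak s_\infty\cap\mathfrak p\subset\mathfrak s$.

*Proof.* Let $H\in\mathfrak s_\infty\cap\mathfrak p$. By (5), $H$ is $B$-orthogonal to $a$ and to $L_\infty$. So $S_\infty H=0$, where $S_\infty$ is the Hessian of $f_\infty$ at $o$. Since $S_\infty^2=D^2$, we get $[H,a]=0$. The flow of $H$ preserves $f_\infty$, so $[H,L_\infty]\subset L_\infty$. By Lemma 5, it suffices to show that $[H,L]\subset L$.

Let $d=\dim W$. Let $\delta$ be the linear form on $\bigwedge^dT_a\mathcal O$ given by the determinant of the projection $[v,a]+w\mapsto v$. Represent $L$ and $L_\infty$ by $d$-vectors $\ell$ and $\ell_\infty$ with $\delta(\ell)=\delta(\ell_\infty)=1$. Put
$$F(t,s)=\delta\big(e^{-\operatorname{ad}(ta+sH)}\ell\big).$$
By (6), $F(t,s)/F(0,s)$ is the Jacobian $J_o(t)$ of the solution $f_s$. As $f_s(o)=f(o)$, equation (1) gives
$$F(t,s)=F(t,0)\,F(0,s).$$

As $t\to\infty$, we have $e^{-t\operatorname{ad}a}\ell/F(t,0)\to\ell_\infty$. Therefore
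$$F(0,s)=\delta(e^{-s\operatorname{ad}H}\ell_\infty)=e^{-\kappa s},$$
where $\kappa$ is the eigenvalue of $\operatorname{ad}H$ on $\ell_\infty$.

Write $\ell=\sum_c\ell_c$ as a sum of nonzero eigenvectors of $\operatorname{ad}H$, with distinct eigenvalues $c$. The last two formulas show that
$$\delta(e^{-t\operatorname{ad}a}\ell_c)=0\qquad\text{for all $t$ and all } c\ne\kappa .$$
For the largest and the smallest $c$, the vector $\ell_c$ represents one of the limits $\lim_{s\to\pm\infty}e^{s\operatorname{ad}H}L$. These limits are Lagrangian, so by (F) both extreme values of $c$ equal $\kappa$. Hence $\ell$ is an eigenvector, and $[H,L]\subset L$. ∎

**Proposition 9.** *Either $\mathfrak s\supset\mathfrak h_\alpha$ for a simple root $\alpha$ of some Iwasawa decomposition, or the Killing fields in $\mathfrak s$ span $\nu^\perp$ on an open dense subset of $U$.*

*Proof.* Take the Iwasawa decomposition given by Proposition 6 for $f_\infty$, and put $\mathfrak t=\mathfrak a\cap a^\perp$. Then $\mathfrak t+\mathfrak n\subset\mathfrak s_\infty$. By Lemma 8, $\mathfrak t\subset\mathfrak s$, and so also $\mathfrak t\subset\bar{\mathfrak s}$.

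Let $\mathfrak m=[\mathfrak t,\mathfrak g]$. It is the sum of the root spaces $\mathfrak g_\beta$ with $\beta$ not proportional to $a$. The decomposition $\mathfrak g=\mathfrak z_{\mathfrak g}(\mathfrak t)\oplus\mathfrak m$ is compatible with $\mathfrak k\oplus\mathfrak p$. It also splits $\mathfrak s$, because $\mathfrak t\subset\mathfrak s$.

Let $H\in\mathfrak t$ and $v\in\mathfrak p$. By the choice of $o$, the spaces $\mathfrak s\cap\mu(T_qX)$ form a smooth vector bundle near $o$. So there is a curve $w(r)\in\mathfrak p$ with $w(0)=H$ and $e^{r\operatorname{ad}v}w(r)\in\mathfrak s$. Differentiating gives
$$[v,H]+w'(0)\in\mathfrak s .$$
Thus $\operatorname{pr}_{\mathfrak k}\mathfrak s\supset[\mathfrak p,\mathfrak t]=\mathfrak k\cap\mathfrak m$. It follows that $\operatorname{pr}_{\mathfrak k}$ maps $\mathfrak s\cap\mathfrak m$ onto $\mathfrak k\cap\mathfrak m$. Using Lemma 8 again,
$$\begin{aligned}\dim(\mathfrak s\cap\mathfrak m)&=\dim(\mathfrak k\cap\mathfrak m)+\dim(\mathfrak s\cap\mathfrak p\cap\mathfrak m)\\&\ge\dim(\mathfrak k\cap\mathfrak m)+\dim(\mathfrak s_\infty\cap\mathfrak p\cap\mathfrak m)\ \ge\ \dim(\mathfrak s_\infty\cap\mathfrak m).\end{aligned}$$

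Since $a$ commutes with $\mathfrak t$, the $\mathfrak t$-weight spaces of $\mathfrak s$ and of $\bar{\mathfrak s}$ have the same dimensions. As $\bar{\mathfrak s}\subset\mathfrak s_\infty$, we conclude that
$$\bar{\mathfrak s}\cap\mathfrak m=\mathfrak s_\infty\cap\mathfrak m\supset\mathfrak n\cap\mathfrak m.\tag{7}$$

Suppose first that $a$ is proportional to a simple root $\alpha$. Then $\mathfrak h_\alpha=\mathfrak t\oplus(\mathfrak n\cap\mathfrak m)$. Choose $H\in\mathfrak t$ on which all other simple roots are positive. Then $\mathfrak n\cap\mathfrak m$ is the sum of all positive eigenspaces of $\operatorname{ad}H$ in $\mathfrak g$. By (7) and the equality of weight multiplicities, it lies in $\mathfrak s$. So $\mathfrak s\supset\mathfrak h_\alpha$.

Otherwise, by (7), the subalgebra $\bar{\mathfrak s}$ contains all simple root spaces. These generate $\mathfrak n$, so $\bar{\mathfrak s}\supset\mathfrak t+\mathfrak n$, which spans a hyperplane at $o$. By semicontinuity of rank, $\mathfrak s$ spans at least a hyperplane at $\exp(ta)o$ for large $t$. By analyticity, it does so on an open dense subset of $X$. On $U$ the span lies in $\nu^\perp$. ∎

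## 6. Proofs of the main results

Let $M$ be isoparametric. Let $f$ be the signed distance on a tubular neighbourhood $U_0$ of a small piece of $M$, and apply Proposition 3. An analytic identity that holds on an open subset of $U_0$ holds on all of $U_0$. Likewise, one that holds on an open subset of $M$ holds on all of $M$.

**Proof of Theorem B.** By Proposition 3 and analyticity, the normal of $M$ is everywhere tangent to $X_c$, or everywhere tangent to $X'$. So $M$ and its parallel hypersurfaces are locally products with the other factor. ∎

**Proof of Theorem A.** The map $I$ is a Riemannian submersion whose horizontal leaves are the maximal flats $nA\,o$. In the coordinates $(n,H)\mapsto n\exp(H)o$, the volume element is $e^{-2\langle\rho,H\rangle}dn\,dH$. So a function $\varphi\circ I$ with $|\nabla\varphi|=1$ has
$$J_p(t)=\det(1+t\operatorname{Hess}\varphi)\,e^{-2t\langle\rho,\nabla\varphi\rangle}.\tag{8}$$
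This shows that the hypersurfaces in case 2 are isoparametric. Those in case 1 have homogeneous parallel hypersurfaces. Those in case 3 are isoparametric because $\pi_\alpha$ is a Riemannian submersion with minimal fibres.

For the converse, we are in case (b) or (c) of Proposition 3.

*Case (c).* By Proposition 6, $\nabla f_0$ is tangent to the flats $nA\,o$ of some Iwasawa decomposition. Hence so is $\nu$, and locally $f=\varphi\circ I$. Comparing (8) with (1) gives
$$-2\langle\rho,\nabla\varphi\rangle=\lambda,\qquad\Delta\varphi=(P'/P)(\varphi).$$
So the level sets of $\varphi$ are isoparametric in the Euclidean space $\mathfrak a$. By Segre's theorem, they are open parts of hyperplanes, spheres or spherical cylinders. Thus locally $\varphi$ is affine, or $\varphi=c\pm\operatorname{dist}(\cdot,E)$ for an affine subspace $E$ of codimension at least two.

If $\varphi$ is affine, $M$ lies in the preimage of a hyperplane under $I$. This preimage is an orbit of a closed subgroup of $NA$, so we are in case 1.

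Otherwise, $\langle\rho,\cdot\rangle$ is constant on an open subset of the unit sphere of $E^\perp$. So $E$ is parallel to $\rho$. The analytic identity $(f-c)^2=\operatorname{dist}(I,E)^2$ extends to $U_0$, and hence $\operatorname{dist}(I,E)^2=c^2$ on $M$. Here $c\ne0$, since $I^{-1}(E)$ contains no hypersurface. This is case 2.

*Case (b).* Apply Proposition 9. If $\mathfrak s\supset\mathfrak h_\alpha$, the fibres of $\pi_\alpha$ are everywhere tangent to $M$. So $M$ is locally $\pi_\alpha^{-1}(M')$. Since the fibres are minimal, $M'$ is isoparametric. This is case 3.

Otherwise, let $G_f$ be the connected subgroup with Lie algebra $\mathfrak s$. Its orbits through generic points of $U_0$ are locally level sets of $f$.

We claim that $G_f$ is closed. If not, the Lie algebra of its closure contains some $Y$ with $Yf\not\equiv0$. The closure then has an open orbit, and so is transitive. It normalizes $G_f$, so all $G_f$-orbits are congruent. This makes $h$ constant, whereas $j$ has at least two exponents.

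The fields in $\mathfrak s$ commute with $\nu$, so their rank is constant along normal geodesics in $U_0$. Hence they span the tangent space of $M$ at some point. The $G_f$-orbit of that point is a closed analytic hypersurface sharing an open set with $M$. It therefore contains $M$, and we are in case 1. ∎

**Proof of Corollary C.** If the root system is reduced, each $X_\alpha$ is real hyperbolic. In case 3, $M'$ is then an open part of a homogeneous hypersurface [Ca]. The preimage of a homogeneous hypersurface under $\pi_\alpha$ is its canonical extension, which is homogeneous [BT]. By analyticity, case 3 is therefore contained in case 1.

If $X$ is of noncompact type and rank two, then $\rho\ne0$ and $\dim\mathfrak a=2$, so case 2 is empty. ∎

**Proof of Corollary D.** Here the components of $I$ are, up to sign, the Euclidean coordinates and Busemann functions of the factors. In the coordinates of (b), $\rho$ is proportional to the vector in (c). The maps $\pi_\alpha$ are the projections to the hyperbolic factors.

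By the proof of Theorem A, $M$ is of type (a), (b) or (c), or it is an open part of $\mathbb R^l\times M_1$ with $M_1$ homogeneous in $\prod_i\mathbb H^{n_i}$. By [DDO], a cohomogeneity one action on this product is orbit equivalent to one of the following:

- the action of a codimension one subgroup of $NA$ containing $N$;
- a cohomogeneity one action on one factor, times the transitive action on the others;
- the diagonal action on two homothetic factors, times the transitive action on the others.

This list does not depend on the $\kappa_i$, because the connected isometry group does not. The codimension one orbits are of types (b), (a) and (d), respectively. Conversely, all four types are isoparametric by Theorem A. ∎
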